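\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\mathrm{Re}}

\title{The complex symplectic action, intersection numbers,\\
and Picard--Lefschetz theory on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct intersection numbers along straight lines for the complex
symplectic action on a twisted loop space. They are integers, they count
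gradient flow lines, they do not depend on the metric, and they obey the
Picard--Lefschetz formula under deformations. This establishes, for these
loop spaces, the infinite dimensional Picard--Lefschetz theory proposed by
Donaldson and Thomas. The construction applies to every automorphism with
nondegenerate fixed points of a compact complex symplectic manifold. It
also applies to every pseudo-Anosov map acting on a generic character
variety of the punctured torus, where the action is the symplectic
counterpart of the complex Chern--Simons functional of a hyperbolic
$3$-manifold. We show that the invariants are nonzero for the figure-eight
knot and for a family of K3 automorphisms.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

Let $x,y$ be critical points of a holomorphic Morse function $f$. In finite
dimensions, the intersection number of their vanishing cycles along the
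segment from $f(x)$ to $f(y)$ is the algebraic number of solutions of
\begin{equation}\label{eq:grad}
\dot u+\nabla f^\theta(u)=0,\qquad f^\theta:=\re(e^{-i\theta}f),\qquad
\theta:=\arg(f(x)-f(y)),
\end{equation}
that run from $x$ to $y$. Massuyeau, Oancea, and Salamon
\cite[Theorem~C]{MOS} proved that these numbers determine the intersection
numbers along all other paths. They did so with a view to a proposal of
Donaldson and Thomas~\cite{DT}: the count should make sense, and behave in
the same way, for certain functions in infinite dimensions which have no
vanishing cycles. The example singled out in~\cite{MOS} is the complex
symplectic action on a loop space, and the existence of the count is left
there as a conjecture. The purpose of this paper is to prove it for
twisted loop spaces with nondegenerate critical points.

Throughout, $(X,I)$ is a complex manifold of dimension $2k$, $\Omega$ is a
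holomorphic symplectic form, and $\phi:X\to X$ is a biholomorphism
preserving $\Omega$. The {\bf twisted loop space}
$$
\cL:=\{x:\R\to X\,|\,x(t)=\phi(x(t+1))\}
$$
is the space of sections of the mapping torus $t:Y\to S^1=\R/\Z$ of $\phi$.
The {\bf complex symplectic action} is the multivalued holomorphic function
$f$ on $\cL$ with differential
$$
df(x)\xi=\int_0^1\Omega(\dot x,\xi)\,dt.
$$
Its critical points are the fixed points of $\phi$. The form $\Omega$ and
the vector field $\p_t$ descend to a closed form $\sigma$ and a vector field
$R$ on $Y$, with $\iota_R\sigma=0$. A fixed point $x$ gives a closed orbit
$O_x$ of $R$. Let $\cO$ be the union of the $O_x$ and define
$$
\Lambda:=H_2(Y,\cO;\Z),\qquad Z:\Lambda\to\C,\qquad Z(A):=\int_A\sigma.
$$
A path in $\cL$ between two critical points represents a class
$A\in\Lambda$, and $f$ decreases by $Z(A)$ along it. If $Z(A)\ne0$ we call
$\arg Z(A)$ the {\bf phase} of $A$. An angle is {\bf noncritical} if it is
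not a phase. This excludes only countably many angles.

By a {\bf metric} we mean a Hermitian metric $g$ on the vertical tangent
bundle $T^vY$ for which the endomorphisms $J_\theta$, defined by
$$
\omega_\theta:=\re(e^{-i\theta}\sigma)=g(J_\theta\cdot,\cdot),
$$
are complex structures. Metrics are reductions of the structure group from
$\Sp(2k,\C)$ to the compact group $\Sp(k)$, so they always exist. No
K\"ahler condition is imposed. Equation~\eqref{eq:grad} now reads
\begin{equation}\label{eq:flow}
\p_su+J_\theta(u)(\p_tu-R(u))=0,
\end{equation}
where $u:\R\times S^1\to Y$ and each $u(s,\cdot)$ is a section.
A {\bf flow line} is a solution with
$0<E(u):=\int|\p_su|^2\,ds\,dt<\infty$, taken up to translation in $s$.
Its class has phase $\theta$. We call $g$ {\bf tame} if the following holds.

\smallskip\noindent{\bf (Bounded)}
The Riemannian metric $g+dt^2$ on $Y$, for which $R$ is a unit normal to
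the fibers, is complete and has positive injectivity radius. Its curvature,
$\sigma$, and $R$ are bounded together with all their covariant derivatives.

\smallskip\noindent{\bf (Displacement)}
The fixed points satisfy $\det(1-d\phi(x))\ne0$, and $d(p,\phi(p))$ has a
positive lower bound outside a compact subset of $X$.

\smallskip\noindent
The number $m$ of fixed points is then finite. Two tame metrics are
{\bf equivalent} if each is bounded, with all derivatives, with respect to
the other. If $X$ is compact and the fixed points are nondegenerate then
all metrics are tame and equivalent.

In contrast to the finite dimensional case, the critical values of $f$ may
be dense, and the periods of $f$ force infinitely many of them to lie on a
common line. Moreover, flow lines can degenerate to {\bf broken flow lines}.
These are chains of flow lines of one angle $\theta$, with trees of
$J_\theta$-holomorphic spheres in the fibers of $Y$ attached to them or to
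their limit orbits. A class $A$ with $Z(A)\ne0$ is {\bf indecomposable} from
$x$ to $y$ if every broken flow line from $x$ to $y$ in the class $A$ is a
single flow line. A flow line is {\bf regular} if the kernel of the
linearized operator is spanned by $\p_su$. Regular flow lines carry signs
(Section~\ref{sec:linear}).

We multiply functions $M:\Lambda\to\Z^{m\times m}$ by convolution and write
$M^t(A):=M(-A)^T$. Given such a function $Q$, define $S_\theta$ by
$S_\theta(0):=1$, by $S_\theta(A):=Q(A)$ if $A$ has phase $\theta$, and by
$S_\theta(A):=0$ otherwise.

\medskip\noindent{\bf Theorem~A.}
{\it Every equivalence class of tame metrics determines a function
$Q:\Lambda\to\Z^{m\times m}$, up to conjugation by a diagonal matrix with
entries $\pm1$, which has the following properties.}

\smallskip\noindent{\bf (Finiteness)}
{\it If $Z(A)=0$ then $Q(A)=0$. For each $r$ there are only finitely many
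$A$ with $Q(A)\ne0$ and $|Z(A)|\le r$. If $X$ is compact then
$\|A\|\le C|Z(A)|$ whenever $Q(A)\ne0$, for some norm on
$\Lambda\otimes\R$ and some $C>0$.}

\smallskip\noindent{\bf (Flow lines)}
{\it For a generic metric in the class all flow lines are regular. For
every such metric, and every class $A$ that is indecomposable from $x$ to
$y$, there are finitely many flow lines from $x$ to $y$ in the class $A$,
and $Q_{xy}(A)$ is their algebraic number.}

\smallskip\noindent{\bf (Symmetry)}
{\it $S_{\theta+\pi}S_\theta^t=1$ for every $\theta$.}

\medskip
The sign ambiguity is the analogue of orienting the vanishing cycles. For
decomposable classes $Q$ is a regularized count. To first order in $Q$ the
symmetry says that $Q(-A)=-Q(A)^T$, which is the case of odd $n$
in~\cite{MOS}.

A {\bf deformation} is a family of triples
$(X_\lambda,\Omega_\lambda,\phi_\lambda)$ with tame metrics $g_\lambda$,
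parametrized by a manifold, such that locally in $\lambda$ the mapping tori
are identified with a fixed $Y$, preserving $t$ and $\cO$, and
$\sigma_\lambda,R_\lambda,g_\lambda$ are continuous in $\lambda$ for the
uniform $C^1$ norm. By Ehresmann's theorem this includes all smooth
families of compact manifolds with nondegenerate fixed points. For a closed
interval $V$ of length less than $\pi$ put
\begin{equation}\label{eq:SV}
S_V:=\prod_{\theta\in V}S_\theta,
\end{equation}
with $\theta$ increasing from left to right. By {\it (Finiteness)} each
$S_V(A)$ is a finite sum.

\medskip\noindent{\bf Theorem~B.}
{\bf (i)} {\it In a deformation, suppose that the endpoints of $V$ are
noncritical at $\lambda=\lambda_0$. Then, for every $A\in\Lambda$, the
matrix $S_V^\lambda(A)$ is constant for $\lambda$ near $\lambda_0$.}

\smallskip\noindent{\bf (ii)}
{\it In a deformation with connected parameter space, $Q^\lambda$ vanishes
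identically either for all $\lambda$ or for none.}

\medskip
Assertion~(i) is the Picard--Lefschetz formula in the form of Kontsevich
and Soibelman~\cite{KS1}. Suppose, for example, that the critical value of
$y$ crosses the segment between those of $x$ and $z$, and that no other
critical point takes part. Let $B$ and $B'$ be the classes from $x$ to $y$
and from $y$ to $z$. Then~(i) says that $Q_{xz}(B+B')$ jumps by
$\pm Q_{xy}(B)Q_{yz}(B')$. This is the reflection formula
of~\cite[Section~8]{MOS}. The sector products $S_V$ take the place of the
braid group orbit of a finite intersection matrix.

Our main noncompact example comes from $3$-manifolds. The cubic surface
$$
X_\kappa:=\{w\in\C^3\,|\,w_1^2+w_2^2+w_3^2-w_1w_2w_3=\kappa+2\},\qquad
\Omega:=\frac{dw_1\wedge dw_2}{2w_3-w_1w_2},
$$
is the $\SL_2(\C)$ character variety of the punctured torus with boundary
trace $\kappa$. It is smooth for $\kappa\ne\pm2$, and $\SL_2(\Z)$ acts on it
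preserving $\Omega$ (see~\cite{Go}). A hyperbolic matrix is the monodromy
of a hyperbolic punctured torus bundle. In the spirit of~\cite{DS}, the
action $f$ is then the restriction of the complex Chern--Simons functional
of this $3$-manifold to paths of flat connections on the fiber.

\medskip\noindent{\bf Theorem~C.}
{\bf (i)} {\it Let $\phi$ be induced by a hyperbolic matrix in $\SL_2(\Z)$.
For all but finitely many $\kappa$ the triple $(X_\kappa,\Omega,\phi)$ has
a canonical class of tame metrics, and these triples form a deformation.}

\smallskip\noindent{\bf (ii)}
{\it For the monodromy
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$
of the figure-eight knot the exceptional values are $\kappa=2,-2,-17/4$.
For every other $\kappa$ we have $m=4$ and $Q\not\equiv0$.}

\medskip
Here is how these results relate to earlier work. The wall-crossing of flow
line counts in finite dimensions is due to Cecotti and Vafa~\cite{CV}.
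Infinite dimensional versions have been proposed by Haydys~\cite{Ha} and
Witten~\cite{Wi}, and, under the name of holomorphic Floer theory, by
Kontsevich and Soibelman~\cite{KS2}, Doan and Rezchikov~\cite{DR}, and
Bousseau~\cite{Bo}. Statements of the type of Theorems~A and~B belong to
the conjectural picture of~\cite{KS2}. We know of no earlier proof for the
complex symplectic action. Lin~\cite{Lin} has studied the related
wall-crossing of holomorphic discs in elliptic K3 surfaces. Stokes
constants of complex Chern--Simons theory were found numerically, with
different boundary conditions, in~\cite{GGM}.

We define $Q$ by factorizing continuation maps which rotate the symplectic
form $\omega_\theta$. Three facts make this possible with classical
transversality. First, for a noncritical angle there are no flow lines and
no spheres; for Lagrangian boundary conditions this was observed by Solomon
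and Verbitsky~\cite{SV}. Second, all Fredholm indices vanish, because
nondegeneracy is a condition of complex codimension one. Third, $Z$
controls the energy although the symplectic form varies; this estimate is
in the spirit of~\cite{LO,Fu}. We do not treat degenerate fixed points,
Lagrangian boundary conditions, or the gauge theoretic flow equations, and
we make no claim about the growth of $Q$.

The estimates are proved in Section~\ref{sec:est}, and
Section~\ref{sec:linear} deals with indices, signs, and generic metrics.
The continuation maps are constructed in Section~\ref{sec:cocycle}.
Theorems~A and~B are proved in Section~\ref{sec:AB}. In
Section~\ref{sec:fold} we compute $Q$ near a collision of two fixed points.
This is used in Section~\ref{sec:C} to prove Theorem~C, and in
Section~\ref{sec:ex} for an example on a K3 surface.

\section{A priori estimates}\label{sec:est}

Fix a tame metric $g$ and assume $m\ge1$. From
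$\sigma(I\cdot,\cdot)=\sigma(\cdot,I\cdot)=i\sigma$ on $T^vY$ we obtain
\begin{equation}\label{eq:key}
IJ_\theta=-J_\theta I,\qquad J_\theta=e^{\theta I}J_0,\qquad
\sigma(v,J_\theta v)=e^{i\theta}|v|^2.
\end{equation}
Hence the class of a flow line satisfies $Z(A)=e^{i\theta}E(u)$. Likewise,
a nonconstant $J_\theta$-holomorphic sphere in a fiber has phase $\theta$.

A {\bf datum} is a triple $D=(\theta,R',J)$. Here $\theta\in\R$, $R'$ is a
vector field on $Y$ with $dt(R')=1$ which agrees with $R$ along $\cO$, and
$J=J_\theta e^\eta$, where $\eta$ is an endomorphism of $T^vY$
anticommuting with $J_\theta$. Every complex structure close to $J_\theta$
has this form. The {\bf size} of $D$ is
$\|R'-R\|_{C^1}+\|\eta\|_{C^0}$. Conjugation by $e^{\theta I/2}$ takes
$J_0$ to $J_\theta$, and so identifies the data of size at most $\eps$ with
a convex set.

Suppose that our triple is the member $\lambda=0$ of a deformation,
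possibly a constant one. For small $\lambda$ the data
$(\theta,R_\lambda,J_{\lambda,\theta})$ are called {\bf ends}. Their size
tends to zero with $\lambda$, uniformly in $\theta$. An end is
{\bf noncritical} if $\theta$ is noncritical for $Z_\lambda$. By
\eqref{eq:key}, applied to $\sigma_\lambda$, {\it a noncritical end has no
flow lines and no nonconstant holomorphic spheres}.

A {\bf homotopy} of size at most $\eps$ is a smooth family
$D_s=(\vartheta(s),R_s,J_s)$ of data of size at most $\eps$, such that
$\vartheta$ takes values in an interval $V$ of length at most $1$ and $D_s$
is equal to an end $D^\pm$ for $\pm s\ge T$. By a {\bf solution} we mean a
finite energy solution of
\begin{equation}\label{eq:cont}
\p_su+J_s(u)(\p_tu-R_s(u))=0.
\end{equation}
For $|s|\ge T$ this is Floer's equation for a symplectomorphism with
nondegenerate fixed points. Hence $u$ converges exponentially to orbits
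$O_x$ and $O_y$ as $s\to-\infty$ and $s\to+\infty$ (see~\cite{Sa}), and it
represents a class in $\Lambda$. The orbits themselves are the
{\bf constant} solutions. Put $\rho:=\min\{1,\mathrm{dist}(\cdot,\cO)\}$.

\begin{lemma}\label{le:energy}
There are constants $c$ and $\eps_0>0$, with $c\eps_0\le1/8$, such that
every solution $u$ in a class $A$, for a homotopy of size at most
$\eps\le\eps_0$, satisfies
\begin{equation}\label{eq:loop}
\max_t\rho(u(s,t))\le c\,\|\p_su(s,\cdot)\|_{L^2(S^1)},
\end{equation}
\begin{equation}\label{eq:energy}
\Bigl|Z(A)-\int e^{i\vartheta(s)}|\p_su|^2\,ds\,dt\Bigr|\le c\,\eps E(u).
\end{equation}
In particular $E(u)/2\le|Z(A)|\le2E(u)$, and if $u$ is nonconstant then the
phase of $A$ lies within $2c\eps$ of $V$.
\end{lemma}

\begin{proof}
By {\it (Displacement)} we have
$\min\{1,d(p,\mathrm{Fix}\,\phi)\}\le c_1d(p,\phi(p))$ for all $p\in X$.
A path $x\in\cL$ joins $\phi(x(1))$ to $x(1)$, and the metrics on the
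fibers over $0\le t\le1$ are uniformly equivalent. Hence every section $x$
of $Y$ satisfies $\max\rho(x)\le c_2\|\dot x-R\|_{L^2}$. Now
$$
\p_tu-R=J_s\p_su+(R_s-R),\qquad |R_s-R|\le\eps\rho.
$$
For $c_2\eps_0\le1/2$ this gives~\eqref{eq:loop}. Since
$\iota_R\sigma=0$, it also follows from~\eqref{eq:key} that
$$
\sigma(\p_su,\p_tu)=e^{i\vartheta(s)}|\p_su|^2
+O(\eps)\bigl(|\p_su|^2+\rho(u)|\p_su|\bigr).
$$
Integrating and using~\eqref{eq:loop} we obtain~\eqref{eq:energy}. Finally,
the integral in~\eqref{eq:energy} has its argument in $V$ and its modulus
between $\cos(1/2)E(u)$ and $E(u)$. This implies the last assertions.
\end{proof}

From now on all homotopies have size at most $\eps_0$. Let
$K\subset\Lambda$ be the set of classes of nonconstant solutions for all
such homotopies, and put $K_r:=\{A\in K\,|\,|Z(A)|\le r\}$. Note that $Z$
does not vanish on $K$.

\begin{lemma}\label{le:finite}
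For every $r$, all solutions with $|Z(A)|\le r$ take values in one compact
subset of $Y$, and $K_r$ is finite. If $X$ is compact then
$\|A\|\le C|Z(A)|$ on $K$.
\end{lemma}

\begin{proof}
We have $E(u)\le2r$. By~\eqref{eq:loop}, the set of $s$ for which
$\max_t\rho(u(s,t))=1$ has measure at most $2c^2r$. Hence every $s$ lies in
an interval $[s_0,s_1]$ of bounded length such that the loops
$u(s_0,\cdot)$ and $u(s_1,\cdot)$ lie in the $1$-neighborhood of $\cO$.

The map $(s,t)\mapsto(s,u(s,t))\in\R\times Y$ is holomorphic for the almost
complex structure which equals $J_s$ on $T^vY$ and takes $\p_s$ to $R_s$.
For $\eps_0$ small this structure is uniformly tamed by
$ds\wedge dt+\omega_\theta$, where $\theta$ is the midpoint of $V$. The
area of the part over $[s_0,s_1]$ is bounded in terms of $r$. By
{\it (Bounded)} the monotonicity lemma~\cite[Section~4.3]{Si} applies:
a holomorphic curve through the center of a ball of a fixed small radius,
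with boundary outside the ball, has at least a fixed area in the ball.
Hence our curve stays within a bounded distance of its boundary. Thus $u$
takes values in a compact submanifold with boundary $Y'$ which depends only
on $r$.

Every class in $H^2(Y',\cO;\R)$ is represented by a closed form $\tau$
vanishing near $\cO$. Then $|\tau|\le C\rho$, and so
$$
|\tau(\p_su,\p_tu)|\le C'\bigl(|\p_su|^2+\rho(u)|\p_su|\bigr).
$$
By~\eqref{eq:loop} this gives $|\int u^*\tau|\le C''E(u)$. Applying this to
a basis we find that only finitely many classes occur. If $X$ is compact we
can take $Y'=Y$, which gives the linear bound. This proves the lemma.
\end{proof}

By these two lemmas the Floer--Gromov compactness theorem~\cite{HS,MS,Sa}
applies in its usual form. A sequence of solutions in a class $A$, for a
convergent sequence of homotopies, has a subsequence converging to a
{\bf broken solution}. This consists of one solution of~\eqref{eq:cont},
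chains of flow lines of the two ends, and attached trees of holomorphic
spheres in the fibers. The classes of the pieces add up to $A$.

We shall also use the following inequality. If $A=B_1+\dots+B_l$ and the
phases of the $B_j$ lie in an interval of length at most $3/2$, then
\begin{equation}\label{eq:sector}
|Z(B_1)|+\dots+|Z(B_l)|\le2|Z(A)|.
\end{equation}

\section{The linearized operator}\label{sec:linear}

The group $\Sp(k)$ is connected and has $\pi_1=\pi_2=0$. Fix an
$\Sp(k)$-trivialization of $T^vY$ along each orbit $O_x$. These
trivializations extend over every connecting cylinder $u$, uniquely up to
homotopy. The linearization of~\eqref{eq:cont} then becomes an operator
$$
\bD_u=\p_s+J_{\vartheta(s)}e^{\eta(s,t)}\p_t+B(s,t):W^{1,p}\to L^p,
\qquad p>2,
$$
on maps $\R\times S^1\to\C^{2k}$. At an end with $\lambda=0$ it converges
to $\p_s+J_\theta(\p_t-a_x(t))$, where $a_x$ is a loop in
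$\mathfrak{sp}(2k,\C)$ with holonomy conjugate to $d\phi(x)$.

Let $\cA$ be the space of pairs $\alpha=(\theta,a)$, where $\theta\in\R$
and $a$ is a loop in $\mathfrak{sp}(2k,\C)$ whose holonomy does not have
the eigenvalue $1$. The excluded loops are the zeros of a nonconstant
holomorphic function on a complex vector space. Hence {\it $\cA$ is
connected}.

The operators of the above form with limits $\alpha,\alpha'\in\cA$ are
Fredholm and form a contractible space. The orientations of their
determinant lines therefore define a double cover $\delta(\alpha,\alpha')$
of $\cA\times\cA$. On the diagonal it is trivialized by the
$s$-independent operator, which is invertible. Linear gluing defines an
associative product
$\delta(\alpha,\alpha')\times\delta(\alpha',\alpha'')\to
\delta(\alpha,\alpha'')$, see~\cite{FH}.

Fix $\alpha_*\in\cA$. An {\bf orientation} of $x$ is a continuous choice of
elements $o_x(\theta)\in\delta(\alpha_*,(\theta,a_x))$ for $\theta\in\R$.
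There are two choices. We orient $\det\bD_u$ by the element whose product
with $o_x(\theta^-)$ is $o_y(\theta^+)$, where $\theta^\pm$ are the angles
of the ends. These orientations are compatible with gluing, and they assign
a sign to every solution with invertible $\bD_u$. They extend by continuity
to ends with $\lambda\ne0$, and there they agree with the orientations
obtained by continuing the $o_x$ in $\lambda$. Any two trivializations
along $O_x$ are homotopic, so all our choices affect the signs only through
the two orientations of each fixed point.

\begin{lemma}\label{le:linear}
{\bf (i)} Every operator $\bD_u$ has index zero.

\smallskip\noindent{\bf (ii)}
The reflection $u(s,t)\mapsto u(-s,t)$, which takes a homotopy from
$\theta^-$ to $\theta^+$ to one from $\theta^++\pi$ to $\theta^-+\pi$,
preserves signs.

\smallskip\noindent{\bf (iii)}
If $\eps_0$ is sufficiently small then $\bD_u$ is invertible, with sign
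$+1$, for every constant solution.
\end{lemma}

\begin{proof}
The index is locally constant on the connected space $\cA\times\cA$ and
vanishes on the diagonal. This proves~(i).

For~(ii) write $\bar\alpha:=(\theta+\pi,a)$. Elements
$o\in\delta(\alpha_*,\alpha)$ and $o'\in\delta(\alpha_*,\alpha')$ determine
an element of $\delta(\alpha,\alpha')$ and, after continuation in $\theta$,
an element of $\delta(\bar\alpha',\bar\alpha)$. Reflection takes the first
to the second up to a sign. This sign does not depend on $o$ and $o'$, so
it is a continuous function on $\cA\times\cA$. It equals $1$ on the
diagonal, and hence everywhere.

For~(iii) let $\nabla_t$ be the connection along $O_x$ defined by the
linearized flow of $R$. It preserves $\sigma$, and
$\|\xi\|_{L^2}\le C\|\nabla_t\xi\|_{L^2}$ by nondegeneracy. An element
$\xi\in\ker\bD_u$ satisfies $\nabla_t\xi=J_s\p_s\xi+O(\eps_0)\xi$. If
$\theta$ is the midpoint of $V$ then, by Stokes' theorem,
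$$
0=\int\omega_\theta(\p_s\xi,\nabla_t\xi)\,ds\,dt
\ge\bigl(\cos(1/2)-C'\eps_0\bigr)\|\p_s\xi\|_{L^2}^2.
$$
Hence $\xi=0$, and $\bD_u$ is invertible by~(i). This remains true while we
contract the path $D_s$ linearly to the constant path
$(\theta,R,J_\theta)$. So the sign is $+1$.
\end{proof}

We next consider flow lines. Denote by $\mathcal F(u)$ the left hand side
of~\eqref{eq:flow}. By~\eqref{eq:key}, every cylinder in the class $A$
satisfies
$$
\int g(I\p_su,\mathcal F(u))\,ds\,dt=\mathrm{Im}\bigl(e^{-i\theta}Z(A)\bigr).
$$
Differentiating this identity at a flow line we find that
$\bD_u^*(I\p_su)=0$. On the other hand, the derivative of $\mathcal F$ with
respect to $\theta$ is $-I\p_su$. Since $\bD_u$ has index zero, $u$ is
regular if and only if the linearization with respect to $(u,\theta)$ is
onto. In this case the kernel and cokernel of $\bD_u$ are spanned by
$\p_su$ and $I\p_su$. Comparing these generators with the orientation of
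$\det\bD_u$ defines the {\bf sign} of $u$, up to one universal convention
which is fixed in Section~\ref{sec:AB}.

As usual, {\bf generic} refers to a residual subset of a separable Banach
space of smooth perturbations. When $Y$ is noncompact the perturbations are
taken to decay at infinity.

\begin{lemma}\label{le:generic}
For a generic metric all flow lines are regular.
\end{lemma}

\begin{proof}
The metrics near $g$ are $g(e^h\cdot,\cdot)$, where $h$ is a section of the
bundle with fiber $I\cdot\mathfrak{sp}(k)$. The derivative of $\mathcal F$
in the direction $h$ is $h\p_su$. By the Sard--Smale theorem it suffices to
show that the linearization with respect to $(u,\theta,h)$ is onto. Suppose
that $\zeta$ annihilates its image. Then $\bD_u^*\zeta=0$, so $\zeta$ is
smooth.

By~\cite[Section~4]{FHS} the zeros of $\p_su$ are isolated, and the points
$(s,t)$ with
$$
\p_su(s,t)\ne0,\qquad
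u(s,t)\notin\cO\cup u((\R\setminus\{s\})\times\{t\})
$$
form an open and dense set. Choosing $h$ with support near the image of
such a point, we find that $\zeta(s,t)$ is orthogonal to $h\p_su(s,t)$ for
every $h$. Since $\Sp(k)$ acts transitively on the unit sphere, the vectors
$hv$ fill the orthogonal complement of $Iv$ for $v\ne0$. Hence
$\zeta=bI\p_su$ for a real valued function $b$ on the connected set where
$\p_su\ne0$. Both $\zeta$ and $I\p_su$ are annihilated by $\bD_u^*$, so
$$
(-\p_sb+(\p_tb)J_\theta)I\p_su=0.
$$
Therefore $b$ is constant. Pairing $\zeta$ with the $\theta$-derivative
gives $bE(u)=0$. Thus $\zeta=0$, and this proves the lemma.
\end{proof}

\section{The continuation cocycle}\label{sec:cocycle}

For ends with $\lambda=0$ we write $\theta$ in place of
$(\theta,R,J_\theta)$.

\begin{proposition}\label{prop:Phi}
Let $D,D'$ be noncritical ends of size at most $\eps<\eps_0$ whose angles
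differ by at most $1$. The signed count of solutions of a generic homotopy
from $D$ to $D'$ defines a function $\Phi(D,D'):\Lambda\to\Z^{m\times m}$
which is independent of the homotopy and has the following properties.

\smallskip\noindent{\bf (Support)}
Its value at $0$ is the identity. Every other class in its support belongs
to $K$ and has its phase within $2c\eps$ of the interval between the two
angles.

\smallskip\noindent{\bf (Cocycle)}
We have $\Phi(D,D)=1$. If the three angles lie in an interval of length $1$
then $\Phi(D,D')\Phi(D',D'')=\Phi(D,D'')$.

\smallskip\noindent{\bf (Duality)}
$\Phi(\theta'+\pi,\theta+\pi)=\Phi(\theta,\theta')^t$.
\end{proposition}

\begin{proof}
We perturb homotopies by varying $J_s$ in the region $|s|<T$. The proof is
the argument of Hofer and Salamon~\cite{HS}, simplified by the absence of
curves at the ends.

\medskip\noindent{\bf Step~1.}
{\it For a generic $d$-parameter family of homotopies from $D$ to $D'$,
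with $d\le1$, the solutions form a $d$-manifold, and no solution $u$ has a
point $u(s,t)$ on a nonconstant $J_s$-holomorphic sphere.}

\medskip\noindent
Constant solutions are regular by Lemma~\ref{le:linear}. Let $u$ be a
nonconstant solution. If $\p_su$ vanished for $|s|<T$ then,
by~\eqref{eq:loop}, $u$ would agree there with a constant solution, which
contradicts unique continuation. Where $\p_su\ne0$ the variations of $J_s$
produce arbitrary local variations of~\eqref{eq:cont}. So the universal
linearization is onto. The dimension is $d$ because the index is zero.

Spheres occur only for $|s|<T$, and each has the same image as a simple
one. Since $c_1(T^vY)=0$, the simple spheres in a given fiber, with one
marked point, have expected dimension $4k-4$. A sphere over $(s,t)$ meets
the graph of $u$ at most in the point $u(s,t)$. We can therefore perturb
$J_s$ near an injective point of the sphere without affecting $u$. Such
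perturbations make the evaluation map on the universal space of simple
spheres a submersion~\cite[Proposition~3.4.2]{MS}. Hence, generically, the
configurations consisting of a solution, a point $(s,t)$, and a simple
sphere through $u(s,t)$ form a manifold of dimension
$$
d+2+(4k-4)-4k=d-2<0.
$$
This proves Step~1.

\medskip\noindent{\bf Step~2.}
{\it The function $\Phi(D,D')$ is well defined.}

\medskip\noindent
The ends have no flow lines. So, by Step~1, every broken solution of a
generic family is an ordinary solution. Hence the solutions from $x$ to $y$
in a class $A$ form a compact oriented $d$-manifold. For $d=0$ we define
$\Phi(D,D')_{xy}(A)$ to be their algebraic number. Any two homotopies are
joined by a linear path, and the case $d=1$ shows that they give the same
number.

\medskip\noindent{\bf Step~3.}
{\it We verify the three properties.}

\medskip\noindent
By Lemma~\ref{le:energy} the solutions in the class $0$ are the constant
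ones, and they have sign $+1$. The rest of {\it (Support)} follows from the
same lemma, applied to arbitrarily small perturbations of a linear
homotopy. The constant homotopy has only constant solutions, so
$\Phi(D,D)=1$.

Now catenate generic homotopies from $D$ to $D'$ and from $D'$ to $D''$,
with a neck of length $L$, and fix $A$. The end $D'$ has no flow lines and
no spheres. So, by Step~1, solutions and broken solutions in the class $A$
converge as $L\to\infty$ to pairs of ordinary solutions. By Floer's gluing
theorem~\cite[Section~3.3]{Sa}, for large $L$ the solutions in the class
$A$ are regular and correspond bijectively to such pairs, and the signs
multiply. As there are no other broken solutions, a small generic
perturbation does not change their number. This proves {\it (Cocycle)}.
The sums in the convolution product are finite by~\eqref{eq:sector} and
Lemma~\ref{le:finite}.

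Finally, reflection interchanges the limits and takes $A$ to $-A$. Hence
{\it (Duality)} follows from Lemma~\ref{le:linear}~(ii).
\end{proof}

\section{Proof of Theorems~A and~B}\label{sec:AB}

We first define $Q$ for the fixed metric $g$. If $Z(A)=0$ put $Q(A):=0$.
If $Z(A)=re^{i\theta}$ with $r>0$, choose noncritical angles
$\theta^-<\theta<\theta^+$, at distance at most $1$, such that $\theta$ is
the only possible phase of a class of $K_{2r}$ in $[\theta^-,\theta^+]$.
Define
\begin{equation}\label{eq:Q}
Q(A):=\Phi(\theta^-,\theta^+)(A).
\end{equation}
By {\it (Support)} with $\eps=0$, {\it (Cocycle)}, and~\eqref{eq:sector},
this does not change when the interval is made smaller. Applying
{\it (Duality)} twice shows that it does not depend on the choice of
$\theta$ modulo $2\pi$.

\begin{lemma}\label{le:factor}
If $\theta^-<\theta^+\le\theta^-+1$ are noncritical then
$\Phi(\theta^-,\theta^+)=S_{[\theta^-,\theta^+]}$.
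\end{lemma}

\begin{proof}
Fix $A$ and put $r:=|Z(A)|$. Subdivide the interval at noncritical angles
$\theta_j$ so that each piece contains at most one phase of $K_{4r}$. Then
$\Phi(\theta^-,\theta^+)$ is the product of the
$\Phi(\theta_{j-1},\theta_j)$. By~\eqref{eq:sector}, only classes $B$ with
$|Z(B)|\le2r$ contribute to its value at $A$. For such a class $B\ne0$ the
matrix $\Phi(\theta_{j-1},\theta_j)(B)$ equals $Q(B)$ if the phase of $B$
lies in $[\theta_{j-1},\theta_j]$, and vanishes otherwise. This gives the
product~\eqref{eq:SV}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Take $\lambda_0=0$ and carry out Sections~\ref{sec:est}--\ref{sec:cocycle}
with this base point. Let $\lambda$ be so close to $0$ that its ends have
size less than $\eps<\eps_0$. The continuation maps that define $Q^\lambda$
can be computed with arbitrarily small perturbations of the paths
$(R_\lambda,J_{\lambda,\vartheta(s)})$. These are also homotopies of size
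at most $\eps$ in our sense, so the maps are among those of
Proposition~\ref{prop:Phi}. It follows that
\begin{equation}\label{eq:close}
Q^\lambda(B)\ne0\quad\Longrightarrow\quad
B\in K,\quad|\arg Z_\lambda(B)-\arg Z(B)|\le2c\eps.
\end{equation}

We prove~(i). Choose an interval $V'$ of length less than $\pi$ which
contains $V$ in its interior. Let $F$ be the set of classes that occur in
decompositions of $A$ into elements of $K$ with phases in $V'$. It is
finite by Lemma~\ref{le:finite}. Subdivide $V$ at noncritical angles
$\theta_0<\dots<\theta_n$ into intervals of length less than $1/2$. Choose
$0<\delta<1/8$ so that the $3\delta$-neighborhoods of $\theta_0$ and
$\theta_n$ are disjoint, lie in $V'$, and contain no phase of a class in
$F$. Assume $2c\eps<\delta$. Choose increasing angles $\theta_j'$ within
$\delta$ of $\theta_j$ which are noncritical for $Z_\lambda$, and let $D_j$
be the corresponding ends with parameter $\lambda$. By {\it (Cocycle)} and
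Lemma~\ref{le:factor},
$$
S^0_V=\Phi(\theta_0,D_0)\prod_{j=1}^n\Phi(D_{j-1},D_j)\,\Phi(D_n,\theta_n)
=\Phi(\theta_0,D_0)\,S^\lambda_{[\theta_0',\theta_n']}\,\Phi(D_n,\theta_n).
$$
By {\it (Support)} the two outer factors vanish on $F$. Hence
$S^0_V(A)=S^\lambda_{[\theta_0',\theta_n']}(A)$. By~\eqref{eq:close}, a
class that contributes to this matrix or to $S_V^\lambda(A)$ lies in $F$,
and its $Z_\lambda$-phase has distance more than $\delta$ from $\theta_0$
and $\theta_n$. So the two matrices agree. This proves~(i).

We prove~(ii). Let $U$ be a connected neighborhood of $0$ on which
\eqref{eq:close} holds. It suffices to show that if $Q^\lambda\not\equiv0$
for one $\lambda\in U$ then the same holds for all $\lambda\in U$. Among
the classes in the supports of all the $Q^\lambda$ with $\lambda\in U$,
choose a class $A$ for which $|Z(A)|$ is minimal. This is possible by
Lemma~\ref{le:finite}. Suppose $A$ is a sum of two or more classes from the
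support of some $Q^\lambda$ whose $Z_\lambda$-phases lie in an interval $V$
of length $1/2$. Then their $Z$-phases lie in an interval of length $1$, so
each summand has smaller $|Z|$. This is impossible. Hence
$S^\lambda_V(A)=Q^\lambda(A)$ whenever such an interval $V$ contains the
$Z_\lambda$-phase of $A$. By~(i), $Q^\lambda(A)$ is constant near every
point of $U$ at which $Z_\lambda(A)\ne0$. Near a point at which
$Z_\lambda(A)=0$ it vanishes, by~\eqref{eq:close} with that point as the
base point. So $Q^\lambda(A)$ is constant on $U$. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Theorem~A]
Two equivalent tame metrics are joined by a path
$g_\lambda=g(e^{\lambda h}\cdot,\cdot)$ of tame metrics. This is a
deformation with constant $Z$. By Theorem~B~(i), $S_V^\lambda(A)$ is
constant along it whenever the endpoints of $V$ are noncritical. For a
sufficiently short interval $V$ around the phase of $A$ this matrix is
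$Q(A)$, for both metrics. Hence $Q$ depends only on the equivalence class
of $g$ and on the orientations.

The {\it (Finiteness)} property follows from Lemma~\ref{le:finite}. For a
short interval $V$ with noncritical endpoints, {\it (Duality)},
{\it (Cocycle)}, and Lemma~\ref{le:factor} give $S_{V+\pi}S_V^t=1$.
Shrinking $V$ to $\theta$ we obtain {\it (Symmetry)}.

It remains to prove {\it (Flow lines)}. By Lemma~\ref{le:generic} we may
assume that all flow lines are regular. Let $A$ be indecomposable from $x$
to $y$, with phase $\theta$. The flow lines from $x$ to $y$ in this class
form a compact discrete set, so they are finite in number.

Choose $\theta^\pm$ as in~\eqref{eq:Q} and a monotone cutoff function
$\beta$ with $\beta(s)=0$ for $s\le-1$ and $\beta(s)=1$ for $s\ge1$. For
$\tau\in[\theta^-,\theta^+]$ consider the homotopy from $\theta^-$ to
$\tau$ given by
$$
\vartheta_\tau(s):=\theta^-+\beta(s)(\tau-\theta^-).
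$$
For $\tau<\theta$ it has no solutions in the class $A$, by
Lemma~\ref{le:energy}. Perturb this family generically in the region
$|s|<1$, leaving it unchanged for $\tau$ near $\theta^-$. Let $\cW$ be the
space of pairs $(\tau,u)$, where $u$ is a solution from $x$ to $y$ in the
class $A$. As in Step~1 of Proposition~\ref{prop:Phi}, it is an oriented
$1$-manifold. Its boundary lies over $\tau=\theta^+$ and has algebraic
number $Q_{xy}(A)$.

If $\theta^+-\theta^-$ and the perturbation are sufficiently small, then
every broken solution from $x$ to $y$ in the class $A$ has no spheres and
exactly one nonconstant piece. Otherwise we could let $\theta^\pm$ tend to
$\theta$ and the perturbation to zero, and apply the compactness theorem to
each piece. The energies of the nonconstant pieces are bounded below, by
Lemma~\ref{le:finite} for cylinders and by energy quantization for spheres.
So the limit would be a broken flow line with a sphere or with two flow
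lines. This contradicts indecomposability.

Hence a sequence in $\cW$ without a convergent subsequence can only
accumulate at the constant solution $O_x$ followed by a flow line in the
class $A$, which forces $\tau=\theta$. The constant solution is regular,
and for the flow line the linearization with respect to $(u,\tau)$ is onto.
By the gluing theorem, with $\tau$ as an additional parameter, each such
flow line gives exactly one end of $\cW$. Since the constant solution has
sign $+1$, the orientation of this end is the sign of the flow line, up to
a universal sign. We fix the convention left open in
Section~\ref{sec:linear} so that the ends and the boundary points of $\cW$
have the same algebraic number. Then $Q_{xy}(A)$ is the algebraic number of
flow lines. This proves Theorem~A.
\end{proof}

\section{Folds}\label{sec:fold}

Let $(X_\lambda,\Omega_\lambda,\phi_\lambda)$ be a holomorphic family of
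complex dimension two over a disc. A fixed point of $\phi_0$ is a
{\bf fold} if, near this point, the fixed point scheme of the family is a
smooth curve on which $\lambda$ has a nondegenerate critical point. For
small $\lambda\ne0$ a fold splits into two nondegenerate fixed points $x$
and $y$. Let $A$ be the class of a short path in $\cL$ from $x$ to $y$.

\begin{theorem}\label{thm:fold}
Suppose the family carries a smooth family of metrics which satisfy
{\it (Bounded)} uniformly in $\lambda$ and are tame for $\lambda\ne0$. Then
$Q^\lambda_{xy}(A)=\pm1$ at every fold, for all sufficiently small
$\lambda\ne0$.
\end{theorem}

\begin{proof}
The proof has three steps.

\medskip\noindent{\bf Step~1.}
{\it The germs of folds form a path connected family. For each of them
$|Z_\lambda(A)|$ is asymptotic to a positive multiple of
$|\lambda|^{3/2}$.}

\medskip\noindent
At a fold, $1-d\phi_0$ has rank one. So there are holomorphic Darboux
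coordinates $(q,p)$, depending on $\lambda$, in which
$d\phi_0(0)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
The map $\phi_\lambda(q,p)=(q',p')$ is then given by a holomorphic
generating function $G_\lambda(q,p')$ via
$$
q'=q+\p_{p'}G_\lambda,\qquad p=p'+\p_qG_\lambda,
$$
and the $2$-jet of $G_0$ is $p'^2/2$. The fixed points are the critical
points of $G_\lambda$, and $Z_\lambda(A)=\pm(G_\lambda(x)-G_\lambda(y))$.
Eliminating $p'$ shows that the fold condition is equivalent to
$$
\p_q^3G\ne0,\qquad\p_q\p_\lambda G\ne0
$$
at the origin, and it gives the asserted asymptotics. The complex line
through two such generating functions contains at most two points at which
these inequalities fail. This proves Step~1.

\medskip\noindent{\bf Step~2.}
{\it For small $\lambda$ the class $A$ is indecomposable, and
$Q_{xy}^\lambda(A)$ is, up to sign, independent of the germ.}

\medskip\noindent
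A germ determines the mapping torus near the orbit of the fold. Let $N$ be
a compact tubular neighborhood of this orbit which, for $\lambda=0$,
contains no other closed section of $R$. By the mean value inequality
\cite[Appendix~C]{RS}, a flow line of sufficiently small energy satisfies
$\sup|\p_su|^2\le CE(u)$. The constants are uniform in $\lambda$, both for
flow lines in $Y_\lambda$ and for flow lines that take values in $N$. If
$E(u)\le|Z_\lambda(A)|$ it follows that
$\sup|\p_tu-R_\lambda|\to0$ as $\lambda\to0$. So every loop $u(s,\cdot)$
that meets $N$ is close to the orbit of the fold. By continuity in $s$, such
a flow line with a limit in $N$ stays in an arbitrarily thin neighborhood
of that orbit.

There are no spheres of small energy. On the sections of $N$ the action is
single valued and has only two critical points, so a flow line from $x$ to
$y$ cannot break. Hence $A$ is indecomposable. By Theorem~A,
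$Q^\lambda_{xy}(A)$ is the algebraic number of flow lines from $x$ to $y$
in $N$, for a generic small perturbation of the metric.

Now join two germs by a path as in Step~1, and join their metrics on $N$.
The above estimates are uniform along the path. Hence, for fixed small
$\lambda\ne0$, the flow lines from $x$ to $y$ in $N$, for all germs of the
path, form a compact space that avoids $\p N$. By the proof of
Lemma~\ref{le:generic} this space is an oriented cobordism, for a generic
path of metrics with regular endpoints. This proves Step~2.

\medskip\noindent{\bf Step~3.}
{\it For one germ there is exactly one flow line, and it is regular.}

\medskip\noindent
Let $\phi^t_\lambda$ be the flow of the holomorphic Hamiltonian
$H=p^2/2+q^3/3-\lambda q$, and put $\phi_\lambda:=\phi_\lambda^1$. Then
$$
\phi_\lambda(z)-z=\Bigl(\int_0^1d\phi_\lambda^t(z)\,dt\Bigr)X_H(z).
$$
The integral is invertible near the origin, because the linearized flow is
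unipotent there. So the fixed point scheme is the critical scheme
$\{p=0,\ q^2=\lambda\}$ of $H$, and the origin is a fold. Use the flow to
identify $N$ with a neighborhood of $S^1\times\{0\}$ in $S^1\times\C^2$,
and choose the standard metric. Then~\eqref{eq:flow} becomes
$$
\p_su+J_\theta\p_tu=J_\theta X_H(u),
$$
where $J_\theta$ is constant. We argue as in~\cite{SZ}. If $v$ is a
$W^{1,2}$ solution of the linearized equation with mean value zero in $t$,
then
$$
2\pi\|v\|_{L^2}\le\|\p_tv\|_{L^2}\le\|\p_sv+J_\theta\p_tv\|_{L^2}
\le2\|v\|_{L^2},
$$
and so $v=0$. Applied to $v=\p_tu$, this shows that $u$ is independent of
$t$. Applied again, it shows that the same holds for the kernel of $\bD_u$.
We are left with the gradient flow of $\pm\re(e^{-i\theta}H)$ on $\C^2$.
Bounded trajectories have $p=0$. In the $q$-plane the only trajectory from
one critical point to the other is the segment between $\pm\sqrt\lambda$.
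The decaying solutions of the linearized equation have zero $p$-component
and are tangent to the one-dimensional unstable manifold in the $q$-plane.
So the flow line is regular. This proves the theorem.
\end{proof}

\section{Proof of Theorem~C}\label{sec:C}

We recall the action of $\SL_2(\Z)$ from~\cite{Go}. Each primitive vector
$\gamma\in\Z^2$ defines a polynomial $\tr_\gamma=\tr_{-\gamma}$ on $\C^3$,
and $\SL_2(\Z)$ permutes these polynomials. For every basis $a,b$ of
$\Z^2$, the triples $(\tr_a,\tr_b,\tr_{a\pm b})$ satisfy the equation of
$X_\kappa$, and $\tr_{a\pm b}$ are the two roots of this equation in the
third variable. For the standard basis $(\tr_a,\tr_b,\tr_{a+b})=w$. Every
element of the group acts by a composition of permutations of the
coordinates and of the involution
$$
\nu(w):=(w_1,w_2,w_1w_2-w_3).
$$

\begin{proof}[Proof of Theorem~C]
The first three steps prove~(i).

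\medskip\noindent{\bf Step~1.}
{\it For $\kappa\ne\pm2$ there is a canonical class of metrics satisfying
{\it (Bounded)}, locally uniformly in $\kappa$.}

\medskip\noindent
The closure $\bar X\subset\C P^3$ of $X_\kappa$ is smooth, and its divisor
at infinity is the triangle $\Delta=\{W_0=W_1W_2W_3=0\}$. By adjunction,
$\Omega$ is a nondegenerate form on the logarithmic tangent bundle of
$(\bar X,\Delta)$. Choose a Hermitian metric on this bundle. In local
coordinates $(\log z_1,z_2)$ or $(\log z_1,\log z_2)$ at infinity, its
coefficients and those of $\Omega$ are smooth functions of $(z_1,z_2)$.
Hence it induces a complete metric on $X_\kappa$ with positive injectivity
radius, for which the curvature and $\Omega$ are bounded with all
derivatives. Any two such metrics are equivalent.

In homogeneous coordinates $\nu$ is given by either of the expressions
\begin{gather*}
[W_0^2:W_0W_1:W_0W_2:W_1W_2-W_0W_3],\\
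[W_0W_3:W_1W_3:W_2W_3:W_1^2+W_2^2-(\kappa+2)W_0^2].
\end{gather*}
One of them is defined at every point except the vertex $[0:0:0:1]$ of
$\Delta$, where the second has base ideal $(W_1,W_2)$. So $\nu$ extends to
a morphism $\bar X'\to\bar X$ from the blow-up of this vertex. Both this
morphism and the blow-down map take the boundary of $\bar X'$ to $\Delta$
and preserve $\Omega$ up to sign. Hence both induce isomorphisms of the
logarithmic tangent bundles. Since $\bar X'$ is compact, $d\nu$ is bounded
with all derivatives. The same then holds for $d\phi$ and $d\phi^{-1}$.
Interpolate between the metric and its pullback under $\phi$, and rescale
conformally to normalize $|\Omega|$. This gives a metric on $T^vY$ which
satisfies {\it (Bounded)}.

All of these constructions can be carried out on the total space of the
family over a small disc of values of $\kappa$.

\medskip\noindent{\bf Step~2.}
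{\it We have $d(p,\phi(p))\to\infty$ as $p\to\infty$ in $X_\kappa$, and
$\kappa$ is a proper function on the fixed point set of $\phi$ in $\C^3$.}

\medskip\noindent
Put $\ell_\gamma:=\log(1+|\tr_\gamma|^2)$. On $\bar X$ we have
$$
[W_1:W_0]=[W_2^2+W_3^2-(\kappa+2)W_0^2:W_2W_3-W_0W_1].
$$
So $w_1$ extends to a morphism $\bar X\to\C P^1$ with poles only on
$\Delta$. Hence $\log(1+|w_1|^2)$ is Lipschitz on $X_\kappa$, and by Step~1
so is every $\ell_\gamma$. If either assertion fails, there is therefore a
sequence $p_n\to\infty$ in $\C^3$, with $\kappa(p_n)$ bounded, such that
$\ell_\gamma(\phi(p_n))-\ell_\gamma(p_n)$ is bounded for each $\gamma$.

We pass to a limit as in~\cite{MoS}. Let $r_n\to\infty$ be the maximum of
$\ell_a,\ell_b,\ell_{a+b}$ at $p_n$, for the standard basis. Along a
subsequence, all the limits $L_\gamma:=\lim\ell_\gamma(p_n)/r_n$ exist. The
function $L$ is nonzero and is invariant under our hyperbolic matrix.

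If $w_3$ is the largest coordinate of a point of $X_\kappa$ and
$|w_3|\ge1$, the cubic equation gives
$$
|w_3|\le C(1+|w_1|)(1+|w_2|),\qquad|w_1w_2|\le C|w_3|.
$$
So, for every basis $a,b$, the largest of $L_a,L_b,L_{a+b}$ is the sum of
the other two. Hence each of $L_{a\pm b}$ equals $L_a+L_b$ or $|L_a-L_b|$.
If $L_a$ and $L_b$ are positive then both values occur, because
$$
\tr_{a+b}+\tr_{a-b}=\tr_a\tr_b,\qquad
\tr_{a+b}\tr_{a-b}=\tr_a^2+\tr_b^2-\kappa-2.
$$
Thus, in all cases, $\{L_{a+b},L_{a-b}\}=\{L_a+L_b,|L_a-L_b|\}$. Choose a
linear form $l$ on $\R^2$ with $|l|=L$ on one triple $a,b,a+b$. By
induction over the Farey tessellation, $L=|l|$ on all primitive vectors.
So $l\ne0$ is an eigenvector of the transposed matrix with eigenvalue
$\pm1$. This contradicts hyperbolicity.

\medskip\noindent{\bf Step~3.}
{\it For all but finitely many $\kappa$ the fixed points are nondegenerate,
and the resulting triples form a deformation.}

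\medskip\noindent
Let $F\subset\C^3$ be the fixed point scheme. Away from the finitely many
critical points of $\kappa$ it is locally defined by two equations. By
Step~2 the map $\kappa:F\to\C$ is finite. So, apart from isolated points
with $\kappa=\pm2$, $F$ is a curve each of whose components meets $X_2$.

The surface $X_2$ is the quotient of $(\C^*)^2$ by inversion, and $\phi$
acts on it by a monomial map. Let $\mu^{\pm1}$ be the eigenvalues of the
matrix. At a fixed point in $X_2$, the eigenvalues of $d\phi$ on $\C^3$ are
$1,\pm\mu,\pm\mu^{-1}$ if the point is smooth, and $1,\mu^2,\mu^{-2}$ if it
is a node. In both cases the tangent space of $F$ is one-dimensional. Hence
every curve in $F$ is generically reduced, and $\kappa:F\to\C$ is \'etale
over all but finitely many values. At these values the fixed points are
nondegenerate, so the metrics of Step~1 are tame.

Over a small disc of such values, lift the coordinate vector fields of the
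disc to vector fields on the family of mapping tori which are bounded with
all derivatives and preserve $t$. After a compactly supported modification
they are tangent to the union of the closed orbits. Their flows identify
the mapping tori as required in the definition of a deformation.

\medskip\noindent{\bf Step~4.}
{\it We prove~(ii).}

\medskip\noindent
The monodromy of the figure-eight knot acts by
$$
\phi(w)=\bigl(w_1w_3-w_2,\ w_3,\ w_3(w_1w_3-w_2)-w_1\bigr).
$$
Its fixed point scheme is the smooth curve $w_2=w_3$, $w_1w_2=w_1+w_2$,
which is parametrized by $w_1\in\C\setminus\{1\}$. On this curve
$$
\kappa=v^2-3v-2,\qquad v:=w_1w_2=\frac{w_1^2}{w_1-1}.
$$
This function has degree four. Its critical points are $w_1=0$ with
$\kappa=-2$, $w_1=2$ with $\kappa=2$, and the two points with $v=3/2$,
where $\kappa=-17/4$. The last two are nondegenerate, so they are folds. By
Theorem~\ref{thm:fold}, $Q$ has entries $\pm1$ for $\kappa$ near $-17/4$.
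By Theorem~B~(ii), $Q\not\equiv0$ for every
$\kappa\in\C\setminus\{2,-2,-17/4\}$. This proves Theorem~C.
\end{proof}

\section{An Example}\label{sec:ex}

For small $\lambda$ let $X_\lambda$ be the elliptic K3 surface over
$\C P^1$ with Weierstrass equation
$$
b^2=a^3+\lambda(a-1)+w^{12}-1,\qquad\Omega_\lambda=\frac{da\wedge dw}{b}.
$$
Let $\phi_\lambda$ be the translation by the section $(a,b)=(1,w^6)$. It
preserves $\Omega_\lambda$. All fibers are irreducible, and the section is
disjoint from the zero section, also over $w=\infty$. Hence the fixed
points of $\phi_\lambda$ are the singular points of the fibers. For
$\lambda=0$ these are twelve cusps, over the twelfth roots of unity.

The complex Hamiltonian flow of $w$ acts by fiberwise translations, and it
is transitive on the smooth part of a cuspidal fiber. Hence, near a cusp,
$\phi_\lambda$ is the time one map of a Hamiltonian $h_\lambda(w)$ with
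$h_\lambda'\ne0$. In the local coordinates $(a,b)$ the critical scheme of
this Hamiltonian is
$$
\{b=0,\ 3a^2+\lambda=0\},
$$
and its linearized flow at the cusp is unipotent. As in Step~3 of the proof
of Theorem~\ref{thm:fold}, the critical scheme is therefore the fixed point
scheme, and each cusp is a fold.

For small $\lambda\ne0$ the automorphism $\phi_\lambda$ thus has $24$
nondegenerate fixed points, which come in twelve pairs. By
Theorem~\ref{thm:fold}, the two critical points of the complex symplectic
action in each pair have intersection number $\pm1$ in the class of the
short path joining them. By Theorem~B~(ii), $Q$ is nonzero for every
deformation of this automorphism through automorphisms with nondegenerate
fixed points.

\begin{thebibliography}{99}
\small
\bibitem{Bo} P.~Bousseau, Holomorphic Floer theory and Donaldson--Thomas
invariants, arXiv:2210.17001.

\bibitem{CV} S.~Cecotti and C.~Vafa, On classification of $N=2$
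supersymmetric theories, {\it Comm. Math. Phys.} {\bf 158} (1993).

\bibitem{DR} A.~Doan and S.~Rezchikov, Holomorphic Floer theory and the
Fueter equation, arXiv:2210.12047.

\bibitem{DT} S.~K.~Donaldson and R.~P.~Thomas, Gauge theory in higher
dimensions, in {\it The Geometric Universe}, Oxford University Press, 1998.

\bibitem{DS} S.~Dostoglou and D.~A.~Salamon, Self-dual instantons and
holomorphic curves, {\it Ann. of Math.} {\bf 139} (1994).

\bibitem{FH} A.~Floer and H.~Hofer, Coherent orientations for periodic
orbit problems in symplectic geometry, {\it Math. Z.} {\bf 212} (1993).

\bibitem{FHS} A.~Floer, H.~Hofer, and D.~A.~Salamon, Transversality in
elliptic Morse theory for the symplectic action, {\it Duke Math. J.}
{\bf 80} (1995).

\bibitem{Fu} K.~Fukaya, Cyclic symmetry and adic convergence in Lagrangian
Floer theory, {\it Kyoto J. Math.} {\bf 50} (2010).

\bibitem{GGM} S.~Garoufalidis, J.~Gu, and M.~Mari\~no, The resurgent
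structure of quantum knot invariants, {\it Comm. Math. Phys.} {\bf 386}
(2021).

\bibitem{Go} W.~M.~Goldman, The modular group action on real
$SL(2)$-characters of a one-holed torus, {\it Geom. Topol.} {\bf 7} (2003).

\bibitem{Ha} A.~Haydys, Fukaya--Seidel category and gauge theory,
{\it J. Symplectic Geom.} {\bf 13} (2015).

\bibitem{HS} H.~Hofer and D.~A.~Salamon, Floer homology and Novikov rings,
in {\it The Floer Memorial Volume}, Birkh\"auser, 1995.

\bibitem{KS1} M.~Kontsevich and Y.~Soibelman, Stability structures, motivic
Donaldson--Thomas invariants and cluster transformations, arXiv:0811.2435.

\bibitem{KS2} M.~Kontsevich and Y.~Soibelman, Holomorphic Floer theory I:
exponential integrals in finite and infinite dimensions, arXiv:2402.07343.

\bibitem{LO} H.~V.~L\^e and K.~Ono, Symplectic fixed points, the Calabi
invariant and Novikov homology, {\it Topology} {\bf 34} (1995).

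\bibitem{Lin} Y.-S.~Lin, Open Gromov--Witten invariants on elliptic K3
surfaces and wall-crossing, {\it Comm. Math. Phys.} {\bf 349} (2017).

\bibitem{MOS} G.~Massuyeau, A.~Oancea, and D.~A.~Salamon, Lefschetz
fibrations, intersection numbers, and representations of the framed braid
group, arXiv:0708.2051.

\bibitem{MS} D.~McDuff and D.~A.~Salamon, {\it $J$-holomorphic Curves and
Symplectic Topology}, second edition, AMS, 2012.

\bibitem{MoS} J.~W.~Morgan and P.~B.~Shalen, Valuations, trees, and
degenerations of hyperbolic structures I, {\it Ann. of Math.} {\bf 120}
(1984).

\bibitem{RS} J.~W.~Robbin and D.~A.~Salamon, Asymptotic behaviour of
holomorphic strips, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}
{\bf 18} (2001).

\bibitem{Sa} D.~A.~Salamon, Lectures on Floer homology, in {\it Symplectic
Geometry and Topology}, IAS/Park City Math. Ser. {\bf 7}, AMS, 1999.

\bibitem{SZ} D.~A.~Salamon and E.~Zehnder, Morse theory for periodic
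solutions of Hamiltonian systems and the Maslov index, {\it Comm. Pure
Appl. Math.} {\bf 45} (1992).

\bibitem{Si} J.-C.~Sikorav, Some properties of holomorphic curves in almost
complex manifolds, in {\it Holomorphic Curves in Symplectic Geometry},
Birkh\"auser, 1994.

\bibitem{SV} J.~P.~Solomon and M.~Verbitsky, Locality in the Fukaya
category of a hyperk\"ahler manifold, {\it Compos. Math.} {\bf 155} (2019).

\bibitem{Wi} E.~Witten, Analytic continuation of Chern--Simons theory,
arXiv:1001.2933.
\end{thebibliography}

\end{document}
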